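\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{claim}[equation]{Claim}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\maxF}{\textsf{Max-CSP}(\cF)}
\newcommand{\maxf}{\textsf{Max-CSP}(f)}
\newcommand{\tp}{\tilde\pi}

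\title{Streaming approximability of all finite CSPs below $\sqrt n$ space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A constraint satisfaction problem $\maxF$ is given by a family $\cF$ of predicates on $[q]^k$. Its $(\gamma,\beta)$-version asks to tell instances of value at least $\gamma$ from instances of value at most $\beta$. Chou, Golovnev, Sudan, and Velusamy classified these problems for sketching algorithms, and asked whether their classification holds for all single-pass streaming algorithms.

We prove a dichotomy for general streaming algorithms. For every $\cF$ and $\gamma$ there is a threshold $\beta^*(\gamma)$, computable to any accuracy, such that the $(\gamma,\beta)$-version on $n$ variables can be solved in $O(\log n)$ space when $\beta<\beta^*(\gamma)$ and needs $\Omega(\sqrt n)$ space when $\beta>\beta^*(\gamma)$. For symmetric Boolean predicates this threshold equals the sketching threshold. In particular, $2/9$ is the optimal ratio for \textsf{Max-3AND} in $o(\sqrt n)$ space, as conjectured. We also prove the conjectured approximation resistance of the monarchy predicates. In general, however, the two thresholds differ: we construct Boolean predicates that are approximation resistant for sketching and yet approximable by a streaming algorithm in logarithmic space.
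\end{abstract}

\section{Introduction}

This paper determines which approximation versions of finite constraint satisfaction problems (CSPs) can be solved in one pass with $o(\sqrt n)$ space. We first fix the problems and the model and review what was known.

\subsection{Finite CSPs}

Fix $q,k\ge2$ and a family $\cF$ of predicates $f:[q]^k\to\{0,1\}$, at least one of which is satisfiable. A \emph{constraint} applies some $f\in\cF$ to $k$ distinct variables out of $n$. An instance $\Psi$ of $\maxF$ is a nonempty list of at most $\mathrm{poly}(n)$ constraints, with repetitions allowed. Its value $\val_\Psi$ is the largest fraction of the constraints that one assignment satisfies. For $0\le\beta<\gamma\le1$, the problem $(\gamma,\beta)$-$\maxF$ is to accept if $\val_\Psi\ge\gamma$ and reject if $\val_\Psi\le\beta$.

For a Boolean predicate $f:\{-1,1\}^k\to\{0,1\}$, we write $\maxf$ for the problem in which $f$ is applied to literals. Its family consists of the predicates $x\mapsto f(z\odot x)$ for $z\in\{-1,1\}^k$, where $\odot$ is the coordinatewise product. Every instance has value at least $\rho(f)=2^{-k}|f^{-1}(1)|$.

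\subsection{Streaming algorithms}

A streaming algorithm reads the constraints once, in adversarial order and without deletions. It may be randomized and must be correct with probability at least $2/3$. Its space is the number of bits it keeps between constraints. It is a \emph{sketching} algorithm if its state on a concatenation of two streams can be computed from its states on the two parts. We call $f$ \emph{approximation resistant} for a class of algorithms if, for every small $\eps>0$, they need $\Omega(\sqrt n)$ space for $(1,\rho(f)+\eps)$-$\maxf$. Constants in space bounds may depend on everything except $n$.

\subsection{Past work}

Kapralov, Khanna, and Sudan \cite{KKS} proved that beating the ratio $1/2$ for \textsf{Max-CUT} takes $\Omega(\sqrt n)$ space. Guruswami, Velingker, and Velusamy \cite{GVV} found nontrivial logarithmic-space algorithms for other Boolean 2CSPs, and Chou, Golovnev, and Velusamy \cite{CGV} determined the optimal ratios for all of these.

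Our starting point is the work of Chou, Golovnev, Sudan, and Velusamy \cite{CGSV}, which they extended to all finite CSPs in \cite{CGSV24}. They showed that either $(\gamma,\beta)$-$\maxf$ has a linear sketch of size $O(\log n)$, or every slightly narrower gap requires sketches of size $\Omega(\sqrt n)$. Against general streaming algorithms they obtained the lower bound only for ``padded one-wise pairs'' of distributions. The first open question in \cite{CGSV} is whether the whole characterization holds for streaming. Singer, Tulsiani, and Velusamy \cite{STV} restated this question in 2026.

Even single examples were unresolved. Boyland, Hwang, Prasad, Singer, and Velusamy \cite{BHP} showed that the sketching ratio of \textsf{Max-3AND} is $2/9$. For streaming they ruled out ratios above about $0.2362$, and showed that padded one-wise pairs cannot reach $2/9$. Singer \cite{Sin} reports an unpublished result of Saxena that the distributions behind the sketching bound can in fact be told apart in a stream. The monarchy predicates of arity at least $5$ are resistant for sketching \cite{Mon}. The streaming analogues of these two sketching bounds are Conjectures 6 and 7 in \cite{Sin}.

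\subsection{Our results}

Our main theorem removes the restriction to sketching algorithms from the dichotomy.

\begin{theorem}\label{thm:main}
For every $\cF$ and $0\le\beta<\gamma\le1$, at least one of the following holds.
\begin{enumerate}
\item $(\gamma,\beta)$-$\maxF$ has an $O(\log n)$-space streaming algorithm.
\item For every $\eps\in(0,\gamma-\beta)$, every streaming algorithm for $(\gamma,\beta+\eps)$-$\maxF$ uses $\Omega(\sqrt n)$ space.
\end{enumerate}
Given $\cF$ and a rational $\gamma$, the value of $\beta$ that divides the two cases can be computed to any prescribed accuracy.
\end{theorem}

The exponent $1/2$ cannot be raised, because $\widetilde O(\sqrt n)$ space beats the $o(\sqrt n)$-space ratio $4/9$ for \textsf{Max-DICUT} \cite{CGV,SSSV23}. Next we compare our threshold with that of \cite{CGSV}. They agree on a large class, which includes all symmetric predicates.

\begin{theorem}\label{thm:sym}
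Let $f:\{-1,1\}^k\to\{0,1\}$ be invariant under a transitive group of permutations of its inputs. Then Theorem~\ref{thm:main} holds for $\maxf$ with a linear sketch in case (1), and the criterion of \cite{CGSV} tells which case holds.
\end{theorem}

So the sketching ratios of \cite{BHP} are optimal for $o(\sqrt n)$-space streaming as well. This proves Conjecture 6 of \cite{Sin}. The same construction proves Conjecture 7.

\begin{theorem}\label{thm:mon}
For $k\ge5$, the monarchy predicate $\one[(k-2)x_1+x_2+\dots+x_k>0]$ is approximation resistant for streaming algorithms.
\end{theorem}

Nevertheless, the question of \cite{CGSV} has a negative answer, even for approximation resistance.

\begin{theorem}\label{thm:sep}
There is $c>0$ such that for infinitely many $k$ some $f:\{-1,1\}^k\to\{0,1\}$ has both of the following properties.
\begin{enumerate}
\item It is approximation resistant for sketching algorithms.
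\item We have $2^{ck}\rho(f)<1-c$, and $(1-c,\,2^{ck}\rho(f))$-$\maxf$ has an $O(\log n)$-space streaming algorithm.
\end{enumerate}
\end{theorem}

\subsection{Contrast with dichotomies for more space or more passes}

Two other regimes were recently classified by the basic linear programming relaxation. Fei, Minzer, and Wang \cite{FMW} did this for multi-pass algorithms. For one pass, integrality gaps give $\Omega(n)$ lower bounds \cite{STV,FMW2}, and the ratio of the relaxation can be approached in $n^{1-\Omega(1)}$ space \cite{ABF}. These results do not determine what one pass achieves in $o(\sqrt n)$ space. For \textsf{Max-DICUT}, for example, the relaxation has ratio $1/2$ rather than $4/9$.

In hard instances built from integrality gaps, each variable has a hidden value with a fixed public distribution. In ours this distribution changes along the stream, and it forms a martingale when time is reversed.

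\subsection{Overview of our analysis}

A streaming algorithm can sample a constraint and then watch everything that happens later to its variables. It can also repeat this recursively. We show that in $o(\sqrt n)$ space nothing more is useful for approximating the value.

\paragraph{Lower bounds from growing pools.}
Our hard streams consist of blocks. Each block draws its $i$th variable from a prescribed pool, and pools only grow and merge with time. The future of a variable therefore says nothing about which member of its current pool it is. We prove that the way in which a block correlates its $k$ pools cannot be detected. As in \cite{GKKRW,KKS,CGSV}, the analytic input is hypercontractivity. We apply it one constraint at a time (compare \cite{GKR}) and add up divergences.

\paragraph{A matching algorithm.}
The algorithm estimates the distribution of the future of a random constraint, to constant depth. It combines the sample-and-count method of Alon, Matias, and Szegedy \cite{AMS} with a random degree reduction in the style of Trevisan \cite{Tre}. (Neighborhood statistics are used with polynomial space in \cite{SSSV25,ABF}.) If it cannot tell a YES instance from a NO instance, we turn that pair into hard streams.

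The obstacle is that futures may be arbitrarily deep. We therefore reschedule copies of the variables into boundedly many rounds. Rescheduling might increase the value, since an assignment can depend on the schedule. Choosing each schedule at a random scale prevents this, by a martingale argument of the kind used for selective prediction \cite{Dru,QV}.

\paragraph{Comparison with sketching.}
For symmetric predicates we let each variable appear in runs of alternating sign and geometrically decreasing length. Its total bias is then as prescribed, but its future does not reveal which run came first. For the separation we design a predicate that forces variables to also appear, in a fixed proportion, in positions without bias. A convex potential shows that no martingale can do this. Streaming and linear sketching were separated earlier for other problems by Kallaugher and Price \cite{KP}.

\subsection{Future questions and work}

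\begin{enumerate}
\item The sketching criterion is decidable exactly \cite{CGSV}, whereas we only approximate our threshold. Is approximation resistance for streaming decidable?
\item The constants in our algorithm are enormous. Can they be made moderate?
\item What is the least arity at which a Boolean predicate separates streaming from sketching?
\end{enumerate}

\subsection{Structure of the paper}

Section~\ref{sec:results} defines the threshold and states our results in detail. Section~\ref{sec:prelim} collects tools. The algorithm is in Section~\ref{sec:alg} and the lower bound is in Section~\ref{sec:lb}. Section~\ref{sec:marg} gives the construction behind Theorems~\ref{thm:sym} and~\ref{thm:mon}, and Section~\ref{sec:sep} proves Theorem~\ref{thm:sep}.

\section{Our Results}\label{sec:results}

All probability spaces are finite, and $\Delta(\Omega)$ is the set of distributions on $\Omega$. We extend each predicate multilinearly to $(\mathbb R^q)^k$. Thus, for distributions $P_i$ on $[q]$, the number $f(P_1,\dots,P_k)$ is the probability that $f$ accepts independent samples from the $P_i$.

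\subsection{Key definitions}

A \emph{template} on a set $\Omega$ of \emph{types} is a distribution $\cT$ on $\cF\times\Omega^k$. A \emph{rounding} is a map $P:\Omega\to\Delta([q])$. We put
\[
\val_\cT(P)=\E_{(f,\omega)\sim\cT}f\big(P(\omega_1),\dots,P(\omega_k)\big),\qquad \val_\cT=\max_P\val_\cT(P).
\]

\begin{definition}[Plan]
A \emph{plan} consists of a probability space $(Z,\pi)$ and a sequence of \emph{blocks} $b=1,\dots,B$. Block $b$ has a predicate $f_b\in\cF$, a weight $w_b>0$, and \emph{pools} $A_{b,1},\dots,A_{b,k}\subseteq Z$ of positive measure. The weights sum to $1$, and the pools are \emph{nested}:
\begin{equation}\label{eq:nest}
\text{for all $b\le b'$ and $i,i'\in[k]$, either }A_{b,i}\subseteq A_{b',i'}\text{ or }A_{b,i}\cap A_{b',i'}=\emptyset.
\end{equation}
\end{definition}

\begin{definition}[Realization]
A \emph{realization} of a plan consists of a probability space $(\Omega,\tp)$, a measure-preserving map $\Omega\to Z$, and a \emph{coupling} $\cD_b\in\Delta(\Omega^k)$ for each block. We identify pools with their preimages in $\Omega$, and require the $i$th marginal of $\cD_b$ to be $\tp(\cdot\mid A_{b,i})$. The \emph{value} of the realization is that of the template which picks $b$ with probability $w_b$ and outputs $f_b$ with a sample from $\cD_b$.
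\end{definition}

\begin{definition}[Streaming threshold]
A \emph{$(\gamma,\beta)$-plan} is a plan that has one realization of value at least $\gamma$ and one of value at most $\beta$. For $\gamma\in(0,1]$ let
\[
\beta^*(\gamma)=\min\big\{\gamma,\ \inf\{\beta:\text{a $(\gamma,\beta)$-plan exists}\}\big\}.
\]
\end{definition}

\subsection{Results on streaming algorithms}

\begin{theorem}[Dichotomy for streaming algorithms]\label{thm:detailed}
Let $0\le\beta<\gamma\le1$.
\begin{enumerate}
\item If $\beta<\beta^*(\gamma)$, then $(\gamma,\beta)$-$\maxF$ has an $O(\log n)$-space streaming algorithm.
\item If $\beta>\beta^*(\gamma)$, then every streaming algorithm for it uses $\Omega(\sqrt n)$ space.
\item Given $\cF$ and rational $\gamma,\eps>0$, one can compute $\beta^*(\gamma)$ to within $\eps$.
\end{enumerate}
\end{theorem}

We prove Parts (1) and (3) in Section~\ref{sec:alg} and Part (2) in Section~\ref{sec:lb}. Theorem~\ref{thm:main} follows at once. In terms of ratios, where an $\alpha$-approximation outputs a number in $[\alpha\val_\Psi,\val_\Psi]$, the dichotomy reads as follows.

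\begin{corollary}
Suppose every predicate in $\cF$ is satisfiable, and let $\alpha=\inf_\gamma\beta^*(\gamma)/\gamma$. For every $\eps>0$, an $(\alpha-\eps)$-approximation is possible in $O(\log n)$ space. If $\alpha+\eps\le1$, an $(\alpha+\eps)$-approximation needs $\Omega(\sqrt n)$ space.
\end{corollary}
\begin{proof}
Fix a small $\tau>0$. For each multiple $\gamma\le1$ of $\tau$ with $\alpha\gamma\ge\tau$, run an amplified algorithm for the gap $(\gamma,\alpha\gamma-\tau)$. Output $\alpha\gamma-\tau$ for the largest accepting $\gamma$, or $0$ if none accepts. With probability $2/3$ the output lies in $[\alpha\val_\Psi-2\tau,\val_\Psi]$. This suffices because $\val_\Psi\ge q^{-k}$. Conversely, choose $\gamma,\beta$ with $\beta^*(\gamma)<\beta<(\alpha+\eps)\gamma$. An $(\alpha+\eps)$-approximation solves the gap $(\gamma,\beta)$.
\end{proof}

\subsection{Results on Boolean CSPs}

For Boolean $f$ we recall the sets of \cite{CGSV}. The set $S^Y_\gamma$ consists of the distributions $\cD$ on $\{-1,1\}^k$ with $\E_{a\sim\cD}f(a)\ge\gamma$. The set $S^N_\beta$ consists of those with $\E_{a\sim\cD}\E_xf(a\odot x)\le\beta$ for every $\theta\in[-1,1]$, where the $x_i$ are independent signs of mean $\theta$. The \emph{marginals} of $\cD$ are the numbers $\mu_i=\E_{a\sim\cD}a_i$.

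\begin{theorem}[{\cite[Theorem 2.3]{CGSV}}]\label{thm:cgsv}
Let $\beta<\gamma$. If no $\cD_Y\in S^Y_\gamma$ and $\cD_N\in S^N_\beta$ have equal marginals, then $(\gamma,\beta)$-$\maxf$ has an $O(\log n)$-space linear sketch. Otherwise, for every $\eps>0$, sketching algorithms need $\Omega(\sqrt n)$ space for the gap $(\gamma-\eps,\beta+\eps)$, and also for the gap $(1,\beta+\eps)$ if $\gamma=1$.
\end{theorem}

In Section~\ref{sec:marg} we turn many such pairs into plans.

\begin{theorem}\label{thm:marg}
Let $\cD_Y\in S^Y_\gamma$ and $\cD_N\in S^N_\beta$ have the same marginals $\mu_1,\dots,\mu_k$. Suppose there are $0<\delta<\mu<1$ and a possibly empty set $J\subseteq[k]$ such that $|\mu_i|=\mu$ for $i\notin J$ and $|\mu_i|=\delta$ for $i\in J$. Suppose also that under $\cD_N$ each coordinate in $J$ is independent of the tuple of all other coordinates. Then $\beta^*(\gamma)\le\beta$.
\end{theorem}

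\begin{proof}[Proof of Theorem~\ref{thm:sym}]
By Theorems~\ref{thm:detailed} and~\ref{thm:cgsv}, it suffices to show that a pair $\cD_Y,\cD_N$ with equal marginals gives $\beta^*(\gamma)\le\beta$. The sets $S^Y_\gamma$ and $S^N_\beta$ are convex and invariant under the group. After averaging, all $\mu_i$ are therefore equal. If $|\mu_1|=1$, both distributions are the same point mass, contradicting $\beta<\gamma$. If $0<|\mu_1|<1$, apply Theorem~\ref{thm:marg} with $J=\emptyset$.

If $\mu_1=0$, let $Z$ be a point and let $\Omega=\{-1,1\}$ be uniform. Take equally weighted blocks, one for each negation pattern $z$. As its coupling use the law of $z\odot a$, with $a\sim\cD_Y$ or $a\sim\cD_N$. The identity rounding gives the first realization value at least $\gamma$. Given $a$, the types are independent and uniform, so every rounding produces literals $a\odot x$ with i.i.d.\ signs $x_i$. Hence the second realization has value at most $\beta$.
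\end{proof}

\subsection{Examples}

\paragraph{Example 1 (\textsf{Max-$k$AND}).}
Let $\alpha_k=2^{-(k-1)}(1-k^{-2})^{(k-1)/2}$. The criterion of Theorem~\ref{thm:cgsv} gives the ratio $\alpha_k$ for odd $k$ and $2\alpha_{k+1}$ for even $k$ \cite{BHP}. By Theorem~\ref{thm:sym}, any better constant ratio needs $\Omega(\sqrt n)$ streaming space.

\paragraph{Example 2 (Monarchy).}
Here we need a pair in which the first coordinate is independent of the others under $\cD_N$.

\begin{proof}[Proof of Theorem~\ref{thm:mon}]
Put $r=k-1\ge4$ and
\[
\delta=\frac1{2^{r-1}-r},\qquad \mu=\frac{1+(r-1)\delta}{r},\qquad \kappa=\frac{(r-1)\delta}{1+\delta}.
\]
Then $0<\delta<\mu<1$. With probability $(1+\delta)/2$, let $\cD_Y$ output $(-1,1,\dots,1)$. Otherwise let it set the first coordinate and one uniformly chosen other coordinate to $1$, and the rest to $-1$. Then $\cD_Y\in S^Y_1$, and its marginals are $(-\delta,\mu,\dots,\mu)$.

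Under $\cD_N$, let the first coordinate be independent with mean $-\delta$. Give the other $r$ coordinates the following density with respect to the uniform distribution, where $e_j$ is their $j$th elementary symmetric polynomial:
\[
1+\mu e_1+\kappa\,e_2\Big/\tbinom r2-\delta\kappa\,e_3\Big/\tbinom r3 .
\]
We check that it is nonnegative. At the all-minus point it equals $1-r\mu+\kappa+\delta\kappa=0$. For $r=4$ its other values are $\frac1{20},\frac45,\frac{39}{20},\frac{16}5$. For $r\ge5$, the bounds $e_1\ge2-r$ and $e_2\ge-r/2$ show that its other values are at least
\[
1-(r-2)\mu-\delta-(r-1)\delta^2=\frac\delta r\big(2^r-r^2-2-r(r-1)\delta\big)\ge0 .
\]
The last step uses $r(r-1)\delta\le2$ and $2^r\ge r^2+4$. So $\cD_N$ is a distribution with the same marginals as $\cD_Y$.

Write $2f-1=x_1(1-U_+-U_-)+U_+-U_-$, where $U_\pm=\prod_{i\ge2}(1\pm x_i)/2$. In the experiment defining $S^N_\beta$ we have $\E U_\pm=2^{-r}(1\pm r\mu\theta+\kappa\theta^2\mp\delta\kappa\theta^3)$. Therefore
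\[
\E[2f-1]=-\delta\theta\big(1-2^{1-r}(1+\kappa\theta^2)\big)+2^{1-r}(r\mu\theta-\delta\kappa\theta^3)=0,
\]
since $r\mu=(2^{r-1}-1)\delta$. Thus $\cD_N\in S^N_{1/2}$, and Theorem~\ref{thm:marg} with $J=\{1\}$ gives $\beta^*(1)\le1/2=\rho(f)$.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

\subsection{Normal forms for realizations}

\begin{lemma}\label{lem:normal}
Suppose a plan has a realization of value $v$.
\begin{enumerate}
\item It has a realization on $Z\times[q]$ in which the second coordinate, used as a rounding, achieves $v$.
\item It has a realization of value at most $v$ on $Z$ itself, and on any given space with a measure-preserving map to $Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), let $P$ be an optimal rounding. Replace each type $\omega$ by its image in $Z$ together with a sample from $P(\omega)$. For (2), replace each type by a random point of the given space, conditioned on having the same image in $Z$. In both cases do this independently in the $k$ coordinates of each coupling, which gives the required marginals. In (2), every rounding of the new types induces a rounding of the old types with the same value.
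\end{proof}

\subsection{Divergence}

We use the chain rule, the data processing inequality and Pinsker's inequality for the Kullback--Leibler divergence, measured in nats. If $p\le1/2$, the divergence of a bit of mean $p(1+a)$ from a bit of mean $p$ is at most $pa^2/(1-p)\le a^2$.

\subsection{Fourier analysis}

Let $x_1,\dots,x_n$ be independent, each taking each of its values with probability at least $\lambda$. If $Q$ is a sum of functions that each depend on at most $j$ of the $x_u$, hypercontractivity \cite[Theorem 10.21]{OD} gives
\begin{equation}\label{eq:hyper}
\|Q\|_p\le(p/\lambda)^{j/2}\|Q\|_2\qquad\text{for }p\ge2.
\end{equation}
We need the following form of the standard level inequalities.

\begin{lemma}\label{lem:level}
Let $U_1,\dots,U_k\subseteq[n]$, and suppose $x_u$ has law $\pi_i$ for all $u\in U_i$. Let $h$ satisfy $\E[h(\omega)\mid\omega_i]=0$ for every $i$, where $\omega\sim\pi_1\times\dots\times\pi_k$. Let $S$ be jointly distributed with $x$ and take at most $2^s$ values, where $1\le s\le n$. Then
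\[
\E_S\sum_{u}\E[h(x_{u_1},\dots,x_{u_k})\mid S]^2=O(s^2n^{k-2}).
\]
The sum is over tuples of distinct indices in $U_1\times\dots\times U_k$, and the constant depends only on $k$, $\lambda$ and $\|h\|_\infty$.
\end{lemma}
\begin{proof}
The orthogonal decomposition of $h$ is $\sum_{I\subseteq[k],\,|I|\ge2}h_I$, where $h_I$ depends only on the coordinates in $I$ and has mean zero in each of them. Fix $I$ and put $j=|I|$. Fix also a value $\sigma$ of $S$, and put $p=2+\log_2(1/\Pr[S=\sigma])$.

For tuples $v\in\prod_{i\in I}U_i$ of distinct indices, let $a_v=\E[h_I(x_v)\mid S=\sigma]$, and let $Q=\sum_va_vh_I(x_v)$. Terms with different index sets are orthogonal, so $\|Q\|_2^2=O(\sum_va_v^2)$. By H\"older's inequality and \eqref{eq:hyper},
\[
\sum_va_v^2=\E[Q\mid S=\sigma]\le\Pr[S=\sigma]^{-1/p}\|Q\|_p\le2(p/\lambda)^{j/2}\|Q\|_2 .
\]
Hence $\sum_va_v^2=O(p^j)$. Over the choice of $\sigma$ we have $\Pr[p>s+2+r]\le2^{-r}$, so $\E p^j=O(s^j)$. Each $v$ extends to at most $n^{k-j}$ tuples $u$, and $s^jn^{k-j}\le s^2n^{k-2}$. Cauchy--Schwarz over the sets $I$ finishes the proof.
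\end{proof}

\section{A Streaming Approximation Algorithm for \textsf{Max-CSP}}\label{sec:alg}

In this section we prove Parts (1) and (3) of Theorem~\ref{thm:detailed}. We define the statistic that the algorithm estimates, reduce correctness to two lemmas, and then prove the lemmas.

\subsection{Algorithm}

An \emph{ordered instance} $H$ of degree $d$ is an instance of any finite size in which every variable occurs between $1$ and $d$ times. The occurrences of each variable carry \emph{ranks} $1,2,\dots$. Rank $1$ should be thought of as the last occurrence, but the orders at different variables need not be compatible.

\begin{definition}[Futures and records]
The \emph{$0$-future} $c_0(e)$ of a constraint $e$ is its predicate. Its \emph{$(r+1)$-future} $c_{r+1}(e)$ consists of its predicate and $k$ lists. Suppose the $i$th variable $v$ of $e$ has rank $j$ there. Then the $i$th list has one entry $(i',c_r(e'))$ for each rank $1,\dots,j-1$, where the occurrence of $v$ of that rank is at position $i'$ of the constraint $e'$.

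For a parameter $T\ge1$, the \emph{record} of $v$ is the list of the pairs $(i',c_T(e'))$ over all its occurrences, in order of rank. We write $\pi_H$ for the law of the record of a uniformly random variable.
\end{definition}

A \emph{formal} $r$-future is any nested list of this shape whose lists have length less than $d$. It has a natural truncation $c|_{r'}$ to each depth $r'\le r$. Let $\cR$ be the finite set of lists $((i_1,c^1),\dots,(i_D,c^D))$, $1\le D\le d$, of positions and formal $T$-futures that are \emph{consistent}. This means that for every $j$, the $i_j$th list of $c^j$ equals $((i_{j'},c^{j'}|_{T-1}))_{j'<j}$. Every record lies in $\cR$.

\begin{lemma}[Records can be estimated]\label{lem:estimate}
From $\eps>0$ one can compute $d$ such that, for all $T$ and $\xi>0$, there is an $O(\log n)$-space streaming algorithm with the following property. For every stream $\Psi$ there is an ordered instance $H$ of degree $d$ with $\val_\Psi\le\val_H\le\val_\Psi+\eps$ such that, with probability at least $2/3$, the algorithm outputs a vector within $\ell_1$ distance $\xi$ of $\pi_H$.
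\end{lemma}

\begin{lemma}[Records determine a plan]\label{lem:sets}
From $d$ and $\eps\in(0,1)$ one can compute $T$ such that there are compact sets $\cY_\gamma,\cN_\beta\subseteq\Delta(\cR)$, for real $\gamma$ and $\beta$, with the following properties.
\begin{enumerate}
\item If $\val_H\ge\gamma$ then $\pi_H\in\cY_\gamma$. If $\val_H\le\beta$ then $\pi_H\in\cN_{\beta+\eps}$.
\item If $\cY_\gamma\cap\cN_\beta\ne\emptyset$, then a $(\gamma,\beta)$-plan exists.
\item The sets $\cN_\beta$ increase with $\beta$, and $\cY_\gamma=\bigcap_{\gamma'<\gamma}\cY_{\gamma'}$. Both families are defined by computable first-order formulas over the reals.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:detailed}, Parts (1) and (3)]
Given $\eps$, take $d$ and $T$ from the lemmas. Suppose $\cY_\gamma\cap\cN_{\beta+2\eps}=\emptyset$, and choose $\xi>0$ smaller than half the distance between these compact sets. The algorithm computes the estimate of Lemma~\ref{lem:estimate}, and accepts if and only if it is within $\xi$ of $\cY_\gamma$. This is correct, because $\val_\Psi\ge\gamma$ gives $\pi_H\in\cY_\gamma$, while $\val_\Psi\le\beta$ gives $\pi_H\in\cN_{\beta+2\eps}$. The two sets are disjoint whenever $\beta+2\eps<\beta^*(\gamma)$, which proves Part (1).

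For Part (3), let $\beta_\eps=\min\{\gamma,\inf\{\beta:\cY_\gamma\cap\cN_\beta\neq\emptyset\}\}$. It can be approximated by binary search, since the theory of the reals is decidable. By Lemma~\ref{lem:sets}(2), $\beta^*(\gamma)\le\beta_\eps$. If $0\le\beta<\beta_\eps-2\eps$, the algorithm above solves the gap $(\gamma,\beta)$, so Part (2) forces $\beta\le\beta^*(\gamma)$. Hence $\beta^*(\gamma)\ge\beta_\eps-2\eps$.
\end{proof}

\subsection{Scheduling}

We first show how to fit unrelated local orders into one global order with boundedly many rounds. A \emph{time} is a string $t\in[d]^L$, and times pass in decreasing lexicographic order. A \emph{schedule} is a string over $[d]$ of length less than $L$, and $\cW$ is the set of schedules. For $\mathbf j\in[d]^k$, call $(t,\sigma_1,\dots,\sigma_k)\in[d]^L\times\cW^k$ \emph{admissible} if each concatenation $\sigma_ij_i$ is a prefix of $t$. Let $N(\mathbf j)$ be the number of admissible tuples. It is positive if $L\ge k$. We will use the following property of the order:
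\begin{equation}\label{eq:order}
\text{if $\sigma j$ is a prefix of $t$, $\sigma j'$ is a prefix of $t'$, and $t$ is no later than $t'$, then $j\ge j'$.}
\end{equation}

Let $\cT$ be a template whose samples $(f,\omega)$ also carry ranks $\mathbf j\in[d]^k$. Its \emph{lift} $\cT^\uparrow$ is a template on $\Omega\times\cW$. It draws $(f,\omega,\mathbf j)$, then a uniform admissible tuple for $\mathbf j$, and outputs $f$ with the types $(\omega_i,\sigma_i)$.

\begin{lemma}[Scheduling preserves the value]\label{lem:lift}
If $0<\eps<1$ and $L\ge16k^2qd^{2k-1}/\eps^2$, then $\val_\cT\le\val_{\cT^\uparrow}\le\val_\cT+\eps$.
\end{lemma}
\begin{proof}
A rounding may ignore the schedule, which gives the first inequality. Now fix a rounding $P$ of $\Omega\times\cW$. For a uniformly random time $t$, define
\[
X_{\omega,j}(t)=\frac dL\sum_{\ell=1}^L\one[t_\ell=j]\,P(\omega,t_{<\ell}),\qquad Q_\omega(t)=\frac1L\sum_{\ell=1}^LP(\omega,t_{<\ell}).
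\]
The vectors $(d\,\one[t_\ell=j]-1)P(\omega,t_{<\ell})$ are martingale differences. Hence $\E\|X_{\omega,j}-Q_\omega\|_2^2\le d/L$, and so $\E\|X_{\omega,j}-Q_\omega\|_1\le\sqrt{qd/L}$. Also $\|X_{\omega,j}\|_1\le d$. Changing one argument at a time gives, for every $g:[q]^k\to\{0,1\}$,
\[
\Big|\E_tg(X_{\omega_1,j_1},\dots,X_{\omega_k,j_k})-\E_tg(Q_{\omega_1},\dots,Q_{\omega_k})\Big|\le kd^{k-1}\sqrt{qd/L}\le\eps/4 .
\]
Given $(f,\omega,\mathbf j)$, the acceptance probability in the lift is the first expectation for $g=f$ divided by the same expectation for $g\equiv1$. It is therefore at most $\E_tf(Q_{\omega_1},\dots,Q_{\omega_k})+\eps$. For each fixed $t$, the map $\omega\mapsto Q_\omega(t)$ is a rounding of $\Omega$. Averaging over $\cT$ completes the proof.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:sets}}

Take $L$ from Lemma~\ref{lem:lift} and let $T=d^L$. Let $r(t)$ count down from $T$ at the first time to $1$ at the last. For a formal $r$-future $c$ with $1\le r\le T$, let $j_i(c)$ be one more than the length of its $i$th list. Let $A(c,i)\subseteq\cR$ consist of the lists whose $j_i(c)$th entry is $(i,c')$ for some $c'$ with $c'|_r=c$. Let $\Pi$ be the polytope of all $\pi\in\Delta(\cR)$ with $\pi(A(c,1))=\dots=\pi(A(c,k))$ for every such $c$.

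\paragraph{Step 1: The plan.}
For $\pi\in\Pi$ we define a plan $\cP(\pi)$ on $\cR\times\cW$, with the product of $\pi$ and the uniform measure. It has a block for each $(t,c,\sigma_1,\dots,\sigma_k)$ such that $c$ is a formal $r(t)$-future and $(t,\sigma_1,\dots,\sigma_k)$ is admissible for $\mathbf j(c)$. This block has the predicate of $c$, the pools $A(c,i)\times\{\sigma_i\}$, and weight proportional to $\pi(A(c,1))/N(\mathbf j(c))$. We sort the blocks by time and drop those of weight zero. Some block remains, because any entry of a list in the support of $\pi$ produces one.

We verify \eqref{eq:nest}. Pools with different schedules are disjoint. So consider $A(c,i)\times\{\sigma\}$ at time $t$ and $A(c',i')\times\{\sigma\}$ at a time $t'$ that is not earlier. By \eqref{eq:order}, $j_i(c)\ge j_{i'}(c')$.
\begin{itemize}
\item If the ranks are equal, both pools test the same entry, and the first tests it to at least the same depth.
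\item Otherwise $t\ne t'$, so $r(t')\le r(t)-1$. By consistency, $c$ specifies the entry tested by the second pool to depth $r(t)-1$.
\end{itemize}
In both cases, either all members of $A(c,i)$ lie in $A(c',i')$ or none do.

\paragraph{Step 2: The sets.}
Let $\cY_\gamma$ be the set of $\pi\in\Pi$ for which $\cP(\pi)$ has a realization of value at least $\gamma$. Define $\cN_\beta$ in the same way with value at most $\beta$. Property (2) is immediate.

By Lemma~\ref{lem:normal}, we may take the types to be $\cR\times\cW\times[q]$ for $\cY_\gamma$ and $\cR\times\cW$ for $\cN_\beta$. Use as unknowns $\pi$, $\tp$, and the nonnegative measures $G_b=\pi(A(c,1))\cD_b$, which are zero for dropped blocks. The marginal conditions say that the $i$th marginal of $G_b$ is $|\cW|$ times the restriction of $\tp$ to the $i$th pool. These conditions are linear. The value condition concerns the sign of
\[
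\sum_b\frac1{N(\mathbf j(c))}\sum_\omega G_b(\omega)\big(f_b(P(\omega_1),\dots,P(\omega_k))-v\big).
\]
For $\cY_\gamma$ it must be nonnegative when $v=\gamma$ and $P$ is the last coordinate. For $\cN_\beta$ it must be nonpositive when $v=\beta$, for every $P$. These are first-order conditions, jointly closed in $v$ and the bounded unknowns. Compactness and property (3) follow.

\paragraph{Step 3: Instances give realizations.}
Let $H$ have variable set $V$, and let $m_c$ of its constraints have $r$-future $c$. Taking the $i$th variable is a bijection from these constraints to the variables with record in $A(c,i)$. So $\pi_H(A(c,i))=m_c/|V|$ for every $i$, and $\pi_H\in\Pi$.

We realize $\cP(\pi_H)$ on the uniform space $V\times\cW$, mapping each variable to its record. The coupling of the block $(t,c,\sigma_1,\dots,\sigma_k)$ picks a uniform constraint with future $c$, say on $v_1,\dots,v_k$, and outputs the types $(v_i,\sigma_i)$. By the bijection, its marginals are as required. The resulting template is exactly the lift of $H$, where $H$ is viewed as a template on $V$. The value of $H$ as a template is $\val_H$, since the variables within a constraint are distinct. Lemma~\ref{lem:lift} now gives property (1). \qed

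\subsection{Proof of Lemma~\ref{lem:estimate}}

\paragraph{Step 1: The ordered instance.}
Let $K=2^\lambda$ for a large integer $\lambda$, and let $d=K-1$. For $s\in\{0,\dots,\lambda-1\}$, let $\Psi_s$ be the stream $\Psi$ with each constraint repeated $2^s$ times, and let $m_s$ be its length. The \emph{height} of an occurrence of $v$ in $\Psi_s$ is the number of occurrences of $v$ from that one to the end, inclusive. For $a\ge0$ and $j\in[d]$, the \emph{segment} $(v,a,j)$ consists of the occurrences of $v$ with height in $[jK^a,(j+1)K^a)$.

For a large integer $M$ we form a random ordered instance $H_s$. Take $M$ copies of every constraint of $\Psi_s$. Let $D_v$ be the degree of $v$ in $\Psi_s$, and let $a_v=\lfloor\log_KD_v\rfloor$. For each $a\le a_v$, create a \emph{cloud} $(v,a)$ of $MK^a$ new variables. Independently for each segment $(v,a,j)$, attach the copies of its occurrences to the cloud $(v,a)$ by a uniformly random injection, and give them rank $j$. If segment $(v,a,j)$ is nonempty, then the injections for all $j'<j$ are bijections. So the ranks at every new variable are consecutive from $1$. Finally, discard unused variables.

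Let $H$ be a disjoint union of all possible outcomes. We choose the multiplicities so that the outcome containing a uniform constraint of $H$ is distributed as $H_s$ with $s$ uniform. Then $\val_H=\E\val_{H_s}$.

\paragraph{Step 2: Its value.}
Copying an assignment to the clouds shows that $\val_H\ge\val_\Psi$. For the other direction, put $\chi_s=\sum_vK^{a_v}/m_s$. We have $K^{a_v}/D_v\le2^{-(\lfloor\log_2D_v\rfloor\bmod\lambda)}$, and this residue is uniform when $s$ is uniform. The ratios $D_v/m_s$ do not depend on $s$ and sum to $k$. Hence $\E\chi_s\le2k/\lambda$.

Fix $s$ and an assignment to the at most $2\chi_sMm_s$ new variables. At most $\chi_sm_s$ constraints of $\Psi_s$ use a cloud $(v,a)$ with $a<a_v$. A copy of any other constraint receives independent uniform members of the top clouds of its variables. So the expected satisfied fraction is at most $\val_\Psi+\chi_s$.

Expose the $kMm_s$ values of the injections one by one. Changing the current value can be compensated by a single swap, which affects at most two constraints. The Doob martingale of the number of satisfied constraints therefore has increments at most $2$. By the Azuma--Hoeffding bound, this number is subgaussian with variance proxy $4kMm_s$. The expected maximum of $N$ centered subgaussian variables with proxy $\nu$ is at most $\sqrt{2\nu\ln N}$. Applying this to all assignments gives $\E[\val_{H_s}\mid s]\le\val_\Psi+\chi_s+\sqrt{16k\chi_s\ln q}$. Thus, for every $M$,
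\[
\val_H\le\val_\Psi+2k/\lambda+k\sqrt{32\ln q/\lambda}.
\]
We choose $\lambda$ to make the error at most $\eps$.

\paragraph{Step 3: Futures in $H$.}
Consider the following random tree. Choose $s$ uniformly, take a uniform constraint of $\Psi_s$ as the root, and expand its $k$ occurrences to depth $T+1$. To \emph{expand} an occurrence in segment $(v,a,j)$ to depth $r\ge1$, do the following independently for each $j'<j$:
\begin{itemize}
\item choose a uniform occurrence in segment $(v,a,j')$;
\item attach a fresh copy of its constraint to the current variable, with rank $j'$;
\item expand the other $k-1$ occurrences of that copy to depth $r-1$.
\end{itemize}
Expansion to depth $0$ does nothing. The tree determines a $(T+1)$-future for its root.

Now explore $H_s$ in the same way from a uniform constraint. This exposes a bounded number of values of the injections. Each new occurrence is uniform among the unexposed copies in its segment. So each step is within $O(1/M)$ of the corresponding step of the tree, and a variable or constraint is met twice with probability $O(1/M)$. For large $M$, the tree therefore approximates the law of the $(T+1)$-future of a uniform constraint of $H$ as closely as we wish. The algorithm below does not depend on $M$.

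\paragraph{Step 4: Sampling the tree in one pass.}
We choose $s$, simulate $\Psi_s$, and select the root by reservoir sampling. Whenever the root is replaced, we start a fresh \emph{explorer} of depth $T+1$ at each of its occurrences.

An explorer of depth $r\ge1$, started at an occurrence of $v$, counts the later occurrences of $v$. It also runs $R$ independent reservoirs, each holding a uniformly random later occurrence of $v$ together with its index. Whenever a reservoir takes a new occurrence, it discards its old explorers and starts explorers of depth $r-1$ at the other $k-1$ occurrences of that constraint. For constant $R$ the total space is $O(\log n)$.

At the end of the stream the counters give the heights, and hence the segments. Suppose the explorer started in segment $(v,a,j)$. For each $j'<j$, it keeps the first reservoir that ended in segment $(v,a,j')$, together with that reservoir's explorers. There are fewer than $K^{a+1}$ later occurrences, and each such segment contains $K^a$ of them. So some segment is missed with probability at most $K(1-1/K)^R$. Conditioned on the segments in which the reservoirs end, the kept occurrences are independent and uniform in their segments, and their explorers have used fresh randomness. The number of kept explorers is bounded independently of $R$. For large $R$, we therefore sample the tree with arbitrarily small error.

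\paragraph{Step 5: From futures to records.}
Fix a list $\varrho\in\cR$ of length $j$, and consider the variables whose record begins with $\varrho$. The number whose record equals $\varrho$ is the number of their occurrences of rank $j$ minus the number of their occurrences of rank $j+1$. Whether an occurrence contributes to either count is determined by its position and the $(T+1)$-future of its constraint.

So the record counts, divided by the number of constraints of $H$, are fixed linear functions of the law of the $(T+1)$-future. They sum to at least $k/d$, and normalizing them gives $\pi_H$. A constant number of parallel copies of the sampler thus estimates $\pi_H$ to within $\xi$. \qed

\section{Streaming Space Lower Bounds for \textsf{Max-CSP}}\label{sec:lb}

Part (2) of Theorem~\ref{thm:detailed} follows from the next theorem and the definition of $\beta^*$.

\begin{theorem}\label{thm:lb}
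If a $(\gamma,\beta)$-plan exists and $0<\eps<\gamma-\beta$, then every streaming algorithm for $(\gamma,\beta+\eps)$-$\maxF$ uses $\Omega(\sqrt n)$ space.
\end{theorem}

\subsection{The planted and null streams}

Fix a realization, and remove its types of probability zero. For $\omega\in\Omega^k$ put
\[
W_b(\omega)=\frac{w_b\,\cD_b(\omega)}{\prod_i\tp(\omega_i)},\qquad \overline W_b(\omega)=w_b\prod_i\frac{\one[\omega_i\in A_{b,i}]}{\pi(A_{b,i})}.
\]
Choose $\kappa>0$ so that $\kappa W_b\le1/2$ and $\kappa\overline W_b\le1/2$ for both realizations of the plan. Let $C$ be a large integer.

The \emph{planted stream} first draws independent types $x_1,\dots,x_n\sim\tp$. Then, for $b=1,\dots,B$ in order, it performs $Cn$ steps. A step picks a uniform tuple $u$ of $k$ distinct variables and emits the constraint $(f_b,u)$ with probability $\kappa W_b(x_u)$. The \emph{null stream} uses $\overline W_b$ in place of $W_b$. Its distribution depends only on the plan.

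\subsection{CSP value of the planted stream}

\begin{lemma}\label{lem:value}
Let the realization have value $v$, let $\eps'>0$, and let $C$ be large enough. With probability $1-o(1)$, the planted stream has $(1+o(1))\kappa Cn$ constraints and value within $\eps'$ of $v$. If $v=1$, it is always satisfiable.
\end{lemma}
\begin{proof}
Condition on types whose frequencies are within $o(1)$ of $\tp$. An assignment defines a rounding $P$, namely its empirical distribution on each type. Every rounding arises in this way up to $o(1)$. The expected number of constraints satisfied by the assignment is $\kappa Cn(\val(P)+o(1))$, uniformly over assignments. The expected total number is $\kappa Cn(1+o(1))$.

Both numbers are sums of $BCn$ independent bits, so the total is concentrated. By Hoeffding's inequality, the satisfied count deviates by $\eps'\kappa Cn/2$ with probability at most $2\exp(-\eps'^2\kappa^2Cn/(2B))$. For large $C$ this allows a union bound over the $q^n$ assignments.

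If $v=1$, give each variable a value in the support of an optimal rounding of its type. This satisfies every constraint that can be emitted.
\end{proof}

\subsection{Indistinguishability from the null stream}

\begin{lemma}\label{lem:indist}
For a deterministic algorithm with space $1\le s\le n$, the divergence of its final state on the planted stream from its final state on the null stream is $O(s^2/n)$.
\end{lemma}
\begin{proof}
Let $V_b$ record, for every variable, which pools of the blocks $b,\dots,B$ contain its type. Then $V_{b+1}$ is a function of $V_b$, and the types are independent given $V_b$. By \eqref{eq:nest}, all members of $A_{b,i}$ belong to the same pools of these blocks. So, given $V_b$, a variable in that pool has a type with law exactly $\pi_i=\tp(\cdot\mid A_{b,i})$.

We track the divergence of the pair $(S,V_b)$, where $S$ is the current state and $b$ is the current block. It is initially zero. By data processing, it does not increase when we replace $V_b$ by $V_{b+1}$.

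Consider one step of block $b$, and put $h=\cD_b/(\pi_1\times\dots\times\pi_k)-1$. The marginal conditions on $\cD_b$ say that $\E[h\mid\omega_i]=0$ for every $i$. In both streams, the tuple $u$ is uniform and independent of $(S,V_b)$. If some $x_{u_i}$ lies outside $A_{b,i}$, neither stream emits a constraint. Otherwise, given $(S,V_b,u)$, the null stream emits with a fixed probability $p\le1/2$, and the planted stream emits with probability $p(1+\E[h(x_u)\mid S,V_b])$.

The next state is a function of $S$, $u$ and the emission bit. By data processing and the chain rule, the divergence therefore grows by at most
\[
\E\Big[\one[x_{u_i}\in A_{b,i}\text{ for all }i]\cdot\E[h(x_u)\mid S,V_b]^2\Big],
\]
with expectations taken in the planted stream. Lemma~\ref{lem:level}, applied conditionally on $V_b$, bounds this by $O(s^2/n^2)$. There are $BCn$ steps.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
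Apply Lemma~\ref{lem:value} to both realizations, with $\eps'=\eps(1-\gamma)/4$ if $\gamma<1$ and with $\eps'=\eps/4$ if $\gamma=1$. To each stream, append $\lfloor\eps\kappa Cn/2\rfloor$ copies of a satisfiable constraint on $k$ new variables. With probability $1-o(1)$, these form a fraction between $\eps/4$ and $\eps/2$ of the stream. The first stream then has value at least $\gamma$, and the second has value at most $\beta+\eps$.

A correct algorithm, with its randomness suitably fixed, thus distinguishes the two planted streams with advantage $1/3-o(1)$. The two share the same null stream. By Lemma~\ref{lem:indist} and Pinsker's inequality, the advantage is $O(s/\sqrt n)$. Hence $s=\Omega(\sqrt n)$.
\end{proof}

\section{Plans from Matching Marginals}\label{sec:marg}

In this section we prove Theorem~\ref{thm:marg}. The pools will be the nodes of the tree of histories of a martingale. We first note that scheduling lets us ignore the order of the blocks.

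\begin{lemma}\label{lem:tree}
Let $Z$ be the set of leaves of a finite rooted tree, and identify each node with the set of leaves below it. Suppose that blocks whose pools are nodes, together with two systems of couplings on $Z$, meet all requirements of a $(\gamma,\beta)$-plan except \eqref{eq:nest}. Then a $(\gamma,\beta+\eps)$-plan exists for every $\eps\in(0,1)$.
\end{lemma}
\begin{proof}
Give each node the rank $1+\text{depth}$, and work on $Z\times\cW$ with a uniform schedule. Split each block evenly among the tuples $(t,\sigma_1,\dots,\sigma_k)$ admissible for its ranks. Use the pools $A_{b,i}\times\{\sigma_i\}$ and the original couplings, and sort the new blocks by time. By \eqref{eq:order}, of two pools with the same schedule, the earlier one is at least as deep. It is therefore contained in the later one or disjoint from it. The two new templates are the lifts of the old ones, so Lemma~\ref{lem:lift} applies.
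\end{proof}

\subsection{The martingale}

Let $R$ and $N$ be large, and write $s_t=(-1)^t$. The process has the following states.
\begin{itemize}
\item States $C_t$ for $0\le t\le R+1$, with value $s_t\mu$.
\item States $B_{t,\ell}$ for $0\le t\le R$ and $1\le\ell\le2N+1$, with value $s_t\delta$ for odd $\ell$ and $-s_t\delta$ for even $\ell$.
\item Terminal states with values $1$ and $-1$.
\end{itemize}
It starts at $C_{R+1}$ and moves according to this table.
\[
\begin{array}{l|l}
\text{state}&\text{possible next states}\\\hline
C_{t+1}&B_{t,1}\text{ or the terminal }-s_t\\
B_{t,\ell},\ \ell\text{ odd},\ \ell\le2N&B_{t,\ell+1}\text{ or }C_t\\
B_{t,\ell},\ \ell\text{ even}&B_{t,\ell+1}\text{ or the terminal }-s_t\\
B_{t,2N+1}&C_t\text{ or the terminal }-s_t\\
C_0&\text{either terminal}
\end{array}
\]
In each row the current value lies strictly between the two next values. We use the transition probabilities that preserve the mean.

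Let $(Z,\pi)$ be the space of complete histories, and let $y:Z\to\{-1,1\}$ be the final value. Partial histories are the nodes of a tree. For a node $A$, the mean $\E[y\mid A]$ is the current value, and we write $\sgn A$ for its sign.

A \emph{random $\mu$-pool} is obtained by choosing $t\in[R]$ uniformly, and then a node in state $C_t$ with probability proportional to its measure. A \emph{random $\delta$-pool} is obtained in the same way from the nodes in the states $B_{t,\ell}$, over all $\ell$. Given the pool $A$, draw $\omega\sim\pi(\cdot\mid A)$ and put $\chi=y(\omega)\sgn A$. Thus $\E[\chi\mid A]=\mu$ for every $\mu$-pool, and $\E[\chi\mid A]=\delta$ for every $\delta$-pool.

\begin{lemma}\label{lem:flat}
Let $\xi>0$, and let $R$ and $N$ be large enough. For every $h:Z\to[-1,1]$ there is $\theta\in[-1,1]$ such that:
\begin{enumerate}
\item for a random $\mu$-pool, both $\E[h(\omega)\mid\chi=1]$ and $\E[h(\omega)\mid\chi=-1]$ are within $\xi$ of $\theta$;
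\item for a random $\delta$-pool, $\E[h(\omega)\chi]$ is within $\xi$ of $\delta\theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $F_t$ be the event of reaching $C_t$, and let $\theta_t=\E[h\mid F_t,\,y=s_t]$. For $t\ge1$, a history that reaches $C_t$ and ends at $-s_t$ must reach $C_{t-1}$. Hence $\E[h\mid F_t,\,y=-s_t]=\theta_{t-1}$. The two means in (1) are therefore $\theta:=\frac1R\sum_{t=1}^R\theta_t$ and $\theta':=\frac1R\sum_{t=1}^R\theta_{t-1}$. They differ by at most $2/R$.

For (2), let $E_t$ be the event of terminating directly from $B_{t,2N+1}$. Optional stopping gives $\pi(F_t)=\frac{1-\mu}{1+\mu}\pi(F_{t+1})$, while $\pi(E_t)\le(\frac{\mu-\delta}{\mu+\delta})^N\pi(F_{t+1})$. So $\pi(E_t)/\pi(F_t)\to0$ as $N\to\infty$, uniformly in $t$. Along any history, the signs of the visited states $B_{t,\ell}$ alternate and sum to $s_t\one_{F_t\cup E_t}$. Summing over the nodes $A$ in these states gives
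\[
\sum_A\pi(A)\,\E[hy\sgn A\mid A]=\E[hys_t\one_{F_t\cup E_t}].
\]
The case $h\equiv1$ shows that $\delta\sum_A\pi(A)=\mu\,\pi(F_t)-\pi(E_t)$. Dividing, we find that the mean of $h\chi$ given $t$ is $\frac\delta\mu\E[hys_t\mid F_t]+o(1)$ as $N\to\infty$. Its average over $t$ is
\[
\frac\delta\mu\Big(\frac{1+\mu}2\,\theta-\frac{1-\mu}2\,\theta'\Big)+o(1)=\delta\theta+O(1/R)+o(1).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:marg}}

To form a random block, choose independent pools $A_1,\dots,A_k$, where $A_i$ is a random $\delta$-pool for $i\in J$ and a random $\mu$-pool otherwise. Use the negation pattern $z_i=\sgn(\mu_i)\sgn A_i$, so that $\E[z_iy\mid A_i]=\mu_i$. For $\cD\in\{\cD_Y,\cD_N\}$, the coupling draws $a\sim\cD$. It then draws each $\omega_i$ independently from $A_i$, conditioned on $z_iy(\omega_i)=a_i$. Its marginals are $\pi(\cdot\mid A_i)$, as required.

With $\cD_Y$, the rounding $y$ produces the literals $a$, and so achieves at least $\gamma$.

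Now use $\cD_N$ and any rounding. Write the mean of the rounding at $\omega$ as $y(\omega)h(\omega)$, and take $\theta$ from Lemma~\ref{lem:flat}. Given $a$, the pairs $(A_i,\omega_i)$ are independent, and each is distributed as $(A,\omega)$ conditioned on $\chi=\sgn(\mu_i)a_i$. The $i$th literal has conditional mean $a_ih(\omega_i)$.

Condition only on $(a_i)_{i\notin J}$. By the hypothesis on $J$, the $k$ literals are still independent. Their means are within $\xi$ of $a_i\theta$ for $i\notin J$, and within $\xi$ of $\mu_i\theta$ for $i\in J$. In the experiment defining $S^N_\beta$, under the same conditioning, the literals are independent with exactly these means. So the rounding achieves at most $\beta+k\xi$. Since $\xi$ is arbitrary, Lemma~\ref{lem:tree} gives $\beta^*(\gamma)\le\beta$. \qed

\section{Separating Streaming from Sketching}\label{sec:sep}

In this section we prove Theorem~\ref{thm:sep}. Logarithms are in base $2$, and $\mathsf H$ is the binary entropy function.

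\subsection{The predicate}

Let $\eta\in(0,1/2)$ be small, let $\ell=\lceil1/\eta\rceil$, and let $m$ be a large multiple of $6$. The \emph{main} inputs $x$ form groups $G_0,G_1,G_2,G_3$ of size $m$ and a group $E$ of size $m+1$. Put $G=G_1\cup G_2\cup G_3$. Let $\cC\subseteq\{-1,1\}^{G\cup G_0}$ consist of the six strings that are constant on each group and equal $-1$ on exactly one of $G_1,G_2,G_3$. Define
\[
g(x)=g_1\one[x_{G\cup G_0}\in\cC]+g_2\one[x_G\equiv1]+g_3\one[x_{G\cup E}\equiv1].
\]
With $\beta_0=2^{-5m}$, the coefficients are the powers of two determined by
\[
g_12^{-4m\mathsf H(13/24)},\ \ g_22^{-3m\mathsf H(2/3)}\in(\beta_0/2,\beta_0],\qquad \rho_3:=g_32^{-4m-1}=2^{\lceil\sqrt m\rceil}\beta_0 .
\]
Since $2<3\mathsf H(2/3)<4\mathsf H(13/24)<4$, all three lie in $[2^{-3m},1/3]$ for large $m$.

To make the predicate Boolean, we add $3m$ \emph{auxiliary} groups of $\ell$ inputs each. Read their products as the binary digits of an integer $I\in[0,2^{3m})$, with product $1$ meaning digit $0$. Let $f=1$ if and only if $I<2^{3m}g(x)$. With uniform auxiliary inputs, $f$ accepts with probability $g(x)$. Its arity is $k\le(6+3\ell)m$.

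\subsection{Resistance to sketching}

\begin{lemma}\label{lem:resist}
For large $m$, the predicate $f$ is approximation resistant for sketching, and $\rho(f)\le7\beta_0+\rho_3$.
\end{lemma}
\begin{proof}
Let $\cD_N$ put $1$ on a uniformly random two thirds of each of $G_1,G_2,G_3$ and on a uniformly random half of $G_0$, with $-1$ on the rest of these groups. It puts $-1$ on $m$ coordinates of $E$. The last coordinate of $E$ is independent with mean $-\tau$, where $\tau$ is chosen below. The auxiliary inputs are uniform and independent.

Let $\cD_Y$ use a uniform member of $\cC$, the same distribution on $E$, and auxiliary groups that are uniform subject to having product $1$. Then $\cD_Y\in S^Y_1$, and the two distributions have equal marginals.

In the experiment defining $S^N_\beta$, with $p=(1+\theta)/2$, the acceptance probability for $\cD_N$ is
\[
V(\theta)=V_0(\theta)+\rho_3(1-\theta^2)^{2m}(1-\tau\theta),\quad\text{where } V_0=6g_1p^{13m/6}(1-p)^{11m/6}+g_2p^{2m}(1-p)^m .
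\]
The polynomial $V_0$ has degree at most $4m$ and is bounded by $7\beta_0$ on $[-1,1]$. By Markov's inequality for polynomials, $|V_0'|$ and $|V_0''|$ are $O(m^4\beta_0)=o(\rho_3)$ there. Choose $\tau=V_0'(0)/\rho_3$, so that $|\tau|\le1/2$. Using $(1-\theta^2)^{2m}\le1-\theta^2$, we get
\[
V(\theta)-V(0)\le\big(O(m^4\beta_0)-\rho_3/2\big)\theta^2\le0 .
\]
Since $V(0)=\rho(f)$, we have $\cD_N\in S^N_{\rho(f)}$, and Theorem~\ref{thm:cgsv} applies. Also $V(0)\le7\beta_0+\rho_3$.
\end{proof}

\subsection{Nonexistence of a plan}

\begin{lemma}\label{lem:noplan}
If $\eta$ is small enough and $m$ is large enough, then $f$ has no $(1-\eta,\,2^{2\eta m}\beta_0)$-plan.
\end{lemma}

Suppose such a plan exists. In this subsection, $o(1)$ tends to zero as $\eta\to0$ and $m\to\infty$, uniformly over plans. By Lemma~\ref{lem:normal}, we may put both realizations on one space $(\Omega,\tp)$ with a function $y:\Omega\to\{-1,1\}$ that achieves at least $1-\eta$ in the first. Let $z_b$ be the negation pattern of block $b$. In both realizations, the \emph{mask} $(z_{b,i}\,y(\omega_i))_i$ has the mean vector $\mu_b$ given by $\mu_{b,i}=z_{b,i}\E[y\mid A_{b,i}]$.

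For any $p:\Omega\to[1/4,3/4]$, consider the rounding that outputs $y(\omega)$ with probability $p(\omega)$, and apply it to the second realization. Given the block and the types, all literals are independent with means in $[-1/2,1/2]$. So $I$ is independent of the main literals $x$, and takes each value with probability at least $2^{-3m}(1-2^{-\ell})^{3m}=2^{-3m-o(m)}$. It follows that $\E g(x)\le2^{o(m)}\beta_0$. Hence
\begin{equation}\label{eq:rare}
\Pr[x_G\equiv1]\le2^{-3m\mathsf H(2/3)+o(m)},\qquad \Pr[x_{G\cup G_0}=c]\le2^{-4m\mathsf H(13/24)+o(m)}\quad\text{for }c\in\cC.
\end{equation}

\paragraph{Step 1: The pools have prescribed means.}
Let $\mu^*_i=1/3$ for $i\in G$ and $\mu_i^*=0$ for $i\in G_0$.

\begin{claim}\label{clm:means}
$\frac1m\sum_bw_b\sum_{i\in G\cup G_0}|\mu_{b,i}-\mu_i^*|=o(1)$.
\end{claim}
\begin{proof}
Take $p\equiv13/24$. Given the mask $a$, the string $c\in\cC$ has probability
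\[
2^{-4m\mathsf H(13/24)}(13/11)^{(\langle a,c\rangle-m/3)/2},
\]
where the inner product is over $G\cup G_0$. By \eqref{eq:rare} and Jensen's inequality in each block, $\sum_bw_b(13/11)^{(\langle\mu_b,c\rangle-m/3)/2}\le2^{o(m)}$. By Markov's inequality, all blocks except a set of weight $o(1)$ satisfy
\begin{equation}\label{eq:corr}
\langle\mu_b,c\rangle\le m/3+o(m)\qquad\text{for all }c\in\cC .
\end{equation}
Discarding a further weight $o(1)$, we may also assume that in the first realization the mask satisfies $f$ with probability $1-o(1)$.

Fix such a block. A satisfying mask either restricts to a member of $\cC$, and then has sum $m$ on $G$, or has sum $3m$ on $G$. Averaging \eqref{eq:corr} over $c$ gives $\sum_{i\in G}\mu_{b,i}\le m+o(m)$. So the mask restricts to a member of $\cC$ with probability $1-o(1)$. Hence $\mu_{b,i}=\alpha_j+o(1)$ for all $i\in G_j$, for some numbers $\alpha_0,\dots,\alpha_3$ with $\alpha_1+\alpha_2+\alpha_3=1$. Now \eqref{eq:corr} reads $1-2\alpha_j+|\alpha_0|\le1/3+o(1)$ for $j=1,2,3$. This forces $\alpha_0=o(1)$ and $\alpha_j=1/3+o(1)$.
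\end{proof}

\paragraph{Step 2: The types have prescribed degrees.}
A \emph{slot} is a pair $(b,i)$ with $i\in G\cup G_0$. Its \emph{kind} is $z_{b,i}\in\{+1,-1\}$ if $i\in G$, and $0$ if $i\in G_0$. Its \emph{load} is $w_b/(m\,\tp(A_{b,i}))$. Let $n_+(\omega)$, $n_-(\omega)$ and $n_0(\omega)$ be the total loads of the slots of each kind whose pool contains $\omega$. Write $u=n_y$ and $v=n_{-y}$. Then $\E n_0=1$, and Claim~\ref{clm:means} gives $\E u=2+o(1)$ and $\E v=1+o(1)$.

\begin{claim}\label{clm:deg}
$\E|n_0-v|=o(1)$.
\end{claim}
\begin{proof}
By Jensen's inequality, the logarithm of each probability in \eqref{eq:rare} is at least the expected logarithm of that probability given the block and the types. This expectation depends only on the marginals of the couplings. Dividing by $m$, and averaging the second bound over $c$, we obtain for every $p:\Omega\to[1/4,3/4]$
\begin{align*}
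\E[u\log p+v\log(1-p)]&\le-3\mathsf H(2/3)+o(1),\\
\E[u'\log p+v'\log(1-p)]&\le-4\mathsf H(13/24)+o(1).
\end{align*}
Here $u'=\frac23u+\frac13v+\frac12n_0$ and $v'=\frac13u+\frac23v+\frac12n_0$, so $\E u'=\frac{13}6+o(1)$ and $\E v'=\frac{11}6+o(1)$.

The first inequality is tight up to $o(1)$ at $p\equiv2/3$. Substitute $p=2/3+\xi\sgn(u-2v)$, where $0<\xi\le1/12$. Taylor's theorem gives $\xi\E|u-2v|\le O(\xi^2)+o(1)$, and so $\E|u-2v|=o(1)$. The second inequality is tight up to $o(1)$ at $p\equiv13/24$, and the same argument gives $\E|11u'-13v'|=o(1)$. Finally, $11u'-13v'=3(u-2v)+(v-n_0)$.
\end{proof}

\paragraph{Step 3: No martingale meets both prescriptions.}

\begin{proof}[Proof of Lemma~\ref{lem:noplan}]
List the slots in reverse block order. Let the $j$th slot have pool $A_j$, kind $\kappa_j$ and load $\lambda_j$. Let $M_j$ be the conditional mean of $y$ given membership in $A_1,\dots,A_j$. This is a martingale. By \eqref{eq:nest}, the set $A_j$ is an atom of this conditioning, so $M_j=\E[y\mid A_j]$ on $A_j$. Thus Claim~\ref{clm:means} says that
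\begin{equation}\label{eq:close}
\sum_j\lambda_j\E\big[\one_{A_j}\,|M_j-\kappa_j/3|\big]=o(1).
\end{equation}
Let $\mathbf n^j$ be the vector $\mathbf n=(n_+,n_-,n_0)$ computed from the first $j$ slots only. It is determined by membership in $A_1,\dots,A_j$. Writing $[r]^+=\max\{r,0\}$, define
\[
\Phi(\mathbf n,M)=\big(|M|-\tfrac13\big)\big[\min\{n_+,n_-\}-n_0\big]^+ +\big[M+\tfrac13\big]^+[n_0-n_-]^+ +\big[\tfrac13-M\big]^+[n_0-n_+]^+ .
\]
This function is convex in $M$ and vanishes at $\mathbf n=0$. We use three further properties.
\begin{enumerate}
\item $\Phi(\mathbf n,\frac13)$ does not depend on $n_+$, and $\Phi(\mathbf n,-\frac13)$ does not depend on $n_-$.
\item $3\Phi(\mathbf n,0)=n_0-\min\{n_+,n_-\}+[n_0-\max\{n_+,n_-\}]^+$, which grows at rate at least $1$ in $n_0$.
\item The change in $\Phi$ caused by adding $\lambda$ to one coordinate of $\mathbf n$ is $3\lambda$-Lipschitz in $M$.
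\end{enumerate}
Together they give
\[
\Phi(\mathbf n^j,M_j)-\Phi(\mathbf n^{j-1},M_j)\ge\lambda_j\one_{A_j}\big(\tfrac13\one[\kappa_j=0]-3|M_j-\kappa_j/3|\big).
\]
By convexity, $\E\Phi(\mathbf n^{j-1},M_j)\ge\E\Phi(\mathbf n^{j-1},M_{j-1})$. Likewise, replacing the final $M_j$ by $y$ cannot decrease the expectation. Summing over $j$ and using \eqref{eq:close}, we obtain
\[
\E\Phi(\mathbf n,y)\ge\tfrac13\E n_0-o(1)=\tfrac13-o(1).
\]
On the other hand, the definition of $\Phi$ gives $\Phi(\mathbf n,y)\le\frac43|n_0-n_{-y}|$ for $y=\pm1$. By Claim~\ref{clm:deg}, its expectation is at most $o(1)$. This is a contradiction.
\end{proof}

\subsection{Putting it together}

\begin{proof}[Proof of Theorem~\ref{thm:sep}]
Fix $\eta$ as in Lemma~\ref{lem:noplan}, put $c=\eta/(6+3\ell)$, and let $m$ be large. Lemma~\ref{lem:resist} gives resistance for sketching, and also $\rho(f)<2^{\eta m}\beta_0$. By Lemma~\ref{lem:noplan},
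\[
2^{ck}\rho(f)<2^{2\eta m}\beta_0\le\beta^*(1-\eta).
\]
Theorem~\ref{thm:detailed} therefore gives an $O(\log n)$-space streaming algorithm for the gap $(1-\eta,2^{ck}\rho(f))$. Since $c\le\eta$, it also solves the gap $(1-c,2^{ck}\rho(f))$.
\end{proof}

\begin{thebibliography}{CGSV24}\small
\bibitem[ABF26]{ABF} A. Azarmehr, S. Behnezhad, and S. Ferrante. Single-pass streaming CSPs via two-tier sampling. arXiv:2604.01575, 2026.
\bibitem[AMS99]{AMS} N. Alon, Y. Matias, and M. Szegedy. The space complexity of approximating the frequency moments. \emph{J. Comput. Syst. Sci.}, 58(1):137--147, 1999.
\bibitem[BHP+22]{BHP} J. Boyland, M. Hwang, T. Prasad, N. Singer, and S. Velusamy. On sketching approximations for symmetric Boolean CSPs. In \emph{APPROX 2022}. arXiv:2112.06319.
\bibitem[CGS+22]{Mon} C.-N. Chou, A. Golovnev, A. Shahrasbi, M. Sudan, and S. Velusamy. Sketching approximability of (weak) monarchy predicates. In \emph{APPROX 2022}. arXiv:2205.02345.
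\bibitem[CGSV21]{CGSV} C.-N. Chou, A. Golovnev, M. Sudan, and S. Velusamy. Approximability of all Boolean CSPs with linear sketches. arXiv:2102.12351, 2021.
\bibitem[CGSV24]{CGSV24} C.-N. Chou, A. Golovnev, M. Sudan, and S. Velusamy. Sketching approximability of all finite CSPs. \emph{J. ACM}, 71(2):15:1--15:74, 2024.
\bibitem[CGV20]{CGV} C.-N. Chou, A. Golovnev, and S. Velusamy. Optimal streaming approximations for all Boolean Max-2CSPs and Max-$k$SAT. In \emph{FOCS 2020}.
\bibitem[Dru11]{Dru} A. Drucker. High-confidence predictions under adversarial uncertainty. arXiv:1101.4446, 2011.
\bibitem[FMW26a]{FMW} Y. Fei, D. Minzer, and S. Wang. A dichotomy theorem for multi-pass streaming CSPs. In \emph{STOC 2026}.
\bibitem[FMW26b]{FMW2} Y. Fei, D. Minzer, and S. Wang. Near-optimal space lower bounds for streaming CSPs. arXiv:2604.01400, 2026.
\bibitem[GKK+09]{GKKRW} D. Gavinsky, J. Kempe, I. Kerenidis, R. Raz, and R. de Wolf. Exponential separation for one-way quantum communication complexity, with applications to cryptography. \emph{SIAM J. Comput.}, 38(5):1695--1708, 2009.
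\bibitem[GKR20]{GKR} S. Garg, P. K. Kothari, and R. Raz. Time-space tradeoffs for distinguishing distributions and applications to security of Goldreich's PRG. arXiv:2002.07235, 2020.
\bibitem[GVV17]{GVV} V. Guruswami, A. Velingker, and S. Velusamy. Streaming complexity of approximating Max 2CSP and Max Acyclic Subgraph. In \emph{APPROX 2017}.
\bibitem[KKS15]{KKS} M. Kapralov, S. Khanna, and M. Sudan. Streaming lower bounds for approximating MAX-CUT. In \emph{SODA 2015}.
\bibitem[KP20]{KP} J. Kallaugher and E. Price. Separations and equivalences between turnstile streaming and linear sketching. In \emph{STOC 2020}.
\bibitem[O'D14]{OD} R. O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.
\bibitem[QV19]{QV} M. Qiao and G. Valiant. A theory of selective prediction. arXiv:1902.04256, 2019.
\bibitem[Sin25]{Sin} N. G. Singer. Nine lower bound conjectures on streaming approximation algorithms for CSPs. arXiv:2510.10714, 2025.
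\bibitem[SSSV23]{SSSV23} R. R. Saxena, N. G. Singer, M. Sudan, and S. Velusamy. Improved streaming algorithms for Maximum Directed Cut via smoothed snapshots. In \emph{FOCS 2023}.
\bibitem[SSSV25]{SSSV25} R. R. Saxena, N. G. Singer, M. Sudan, and S. Velusamy. Streaming algorithms via local algorithms for Maximum Directed Cut. In \emph{SODA 2025}.
\bibitem[STV26]{STV} N. G. Singer, M. Tulsiani, and S. Velusamy. Optimal single-pass streaming lower bounds for approximating CSPs. arXiv:2604.08731, 2026.
\bibitem[Tre01]{Tre} L. Trevisan. Non-approximability results for optimization problems on bounded degree instances. In \emph{STOC 2001}.
\end{thebibliography}

\end{document}
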